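# On Jumps, Safety, and Higher-Order Languages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Game machines evaluate λ-terms by jumping along pointers. On simply typed recursive programs these pointers become the links of collapsible pushdown automata, and the programs that do not need them are called *safe*. The word languages of safe programs are context-sensitive. It has been open whether the same holds without safety, and whether dropping safety adds any word languages at all. We settle both questions: there is a word language of order 6 that is not context-sensitive, and that therefore has no safe grammar of any order. More generally, every problem in k-EXPTIME reduces to a fixed language of order k+5. It follows that no abstract machine can evaluate all such programs in space polynomial in their output. By a separate short argument, we also show that equivalence of recursion schemes is undecidable at order 4.

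## 1 Introduction

This paper asks what pointers add to the power of higher-order programs, and what they cost in space. We first recall where the question comes from.

**Jumps and Backtracking.** The Interaction Abstract Machine (IAM) finds the argument of a variable by retracing its own steps. The Jumping Abstract Machine (JAM) follows a stored pointer instead, and it is isomorphic to the Pointer Abstract Machine of Hyland–Ong games [1, 12, 13]. Catozi, Dal Lago and Vanoni [9] interpolate between the two with the Parametric JAM (PaJAM), which jumps once backtracking is nested k deep. Its overhead is polynomial for every finite k, because it visits intersection types only up to a fixed depth. They leave open how much *space* these machines need, and how they relate to game semantics. The space of the IAM is itself known to be delicate [2].

**Higher-Order Grammars.** Types have bounded depth from the outset in simply typed programs. With recursion and nondeterministic choice, such programs are the *higher-order grammars*; their deterministic version are the *recursion schemes*. They are a main application of both game semantics and intersection types [22].

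A grammar of order m can be run on a stack of stacks, nested m times, equipped with links and with a *collapse* operation that jumps along them [15]. The links implement the pointers of game semantics. For *safe* grammars the pointers can be reconstructed [7], and plain iterated stacks suffice [11, 17].

**Space and Safety.** Inaba and Maneth [16] proved that safe languages of every order are context-sensitive. Thus a safe program can always produce an output of length n in space O(n), however long its ordinary evaluation is. Two questions have remained open (see [22, 23]):

1. Are all higher-order word languages context-sensitive?
2. Is every higher-order word language generated by a safe grammar?

The known answers at low orders are positive. Question 1 holds up to order 3, by Kobayashi, Inaba and Tsukada [19] (see also [4]). Question 2 holds at order 2, by Aehlig, de Miranda and Ong [3]. Parys [23] showed that collapse cannot be eliminated from *deterministic* automata, but his separating language has a nondeterministic safe grammar.

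**Contributions.** We answer both questions negatively.

- In Sect. 3 we show how an unsafe grammar can store a number. The grammar cannot read that number, but any wrong guess about it leaves a trace in the output.
- In Sect. 4 we use this to reduce every language in k-EXPTIME to a language of order k+5.
- In Sect. 5 we obtain an order-6 language that is neither context-sensitive nor safe. We also obtain space lower bounds for every evaluator, including the PaJAM at any depth and with any garbage collector.
- In Sect. 6 we treat a third open problem from [22]. Equivalence of recursion schemes is decidable at order 1, by Sénizergues' theorem [26]. We prove it undecidable at order 4.

Up to logspace reductions, then, safe languages reach NP, while unsafe ones reach every elementary problem. Our space bounds are lower bounds; we do not compute the exact space used by the PaJAM.

**Related Techniques.** Making an unreliable computation reliable by checking at the end that nothing was lost is a standard idea for lossy counter machines [25]. What is new here is that closures and call-by-name choice implement it. Sect. 6 encodes Hilbert's tenth problem with Church numerals, as in [18]. It also uses products that vanish on an interval, a device from polynomial automata [6, 8].

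## 2 Higher-Order Grammars

Simple types are built from o and →. Their *order* is given by ord(o) = 0 and ord(A → B) = max(ord(A)+1, ord(B)).

A *grammar* has finitely many terminals of type o → o, a constant `end` of type o, and finitely many typed nonterminals, including a start symbol S of type o. Its rules have the form X x₁ … xₙ → t, where both sides have type o and t is built by application from the xᵢ, terminals, `end` and nonterminals. A nonterminal may have any finite number of rules, and we separate alternatives by |. The order of the grammar is the largest order of a nonterminal.

Evaluation is call-by-name. A closed term of type o has one of three shapes:

- X t₁ … tₙ takes a *silent step*, by any rule for X;
- a t, with a a terminal, *prints* a and continues as t;
- `end` stops.

A term *generates* the words printed by its runs that reach `end`. The language L(G) consists of the words generated by S.

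A grammar is *safe* if its types list their arguments by non-increasing order, and no argument of order ℓ in a right-hand side contains a parameter of order less than ℓ. These are the grammars of Damm's OI hierarchy [10, 17].

For a set U of terms, we write t ⇒ U when two conditions hold. Every member of U is reachable from t by silent steps, and every run from t to `end` passes through U before printing anything. In that case, t generates exactly the words generated by the members of U.

**Results We Rely On.** Let exp₀(n) = n and exp_{k+1}(n) = 2^{exp_k(n)}. The class k-EXPTIME is deterministic time exp_k(n^{O(1)}). The context-sensitive languages are those in NSPACE(n).

- **(F1)** Every language generated by a safe grammar is in NSPACE(n) and in NP [16].
- **(F2)** One-way nondeterministic m-iterated pushdown automata accept exactly the languages of safe grammars of order m [11].
- **(F3)** For k ≥ 1, two-way nondeterministic multi-head (k+1)-iterated pushdown automata accept exactly the languages in k-EXPTIME [14].
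- **(F4)** For m ≥ 2, every language of order m is in (m−1)-EXPTIME [20].

We never need to look inside an iterated pushdown. Our task is only to implement the two-way heads of (F3).

## 3 Pools and Sweeps

The position of a head is a number between 0 and n. We represent it by splitting n distinct tokens between two *pools*. The following types are used throughout.

| Name | Definition | Order |
|---|---|---|
| Tok | o → o | 1 |
| Pool | (Tok → o) → o | 3 |
| Ret | Pool → Pool → o | 4 |
| Sweep | Pool → Pool → Pool → Pool → Ret → o | 5 |

**Tokens and Pools.** We use terminals a and b, and nonterminals A : Tok → Tok, Gen : Tok → Pool, Add : Tok → Pool → Pool and Nil : Pool. The last one has no rules.

```
A t z      →  a (t z)
Gen t c    →  c t  |  Gen (A t) c
Add t p c  →  c t  |  p c
```

The *tokens* are τ₀ := b and τᵢ₊₁ := A τᵢ. The term τᵢ z prints aⁱb and continues as z.

The *pools* are the terms Nil, All := Gen b, and Add τᵢ p with p a pool. Their *contents* are

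⟦Nil⟧ := ∅,  ⟦All⟧ := ℕ,  ⟦Add τᵢ p⟧ := {i} ∪ ⟦p⟧.

**Lemma 1 (Picking).** For every pool p and every closed c : Tok → o, we have p c ⇒ {c τᵢ : i ∈ ⟦p⟧}.

*Proof.* By induction on p. The term Nil c has no run to `end`. A run from Gen τ₀ c that reaches `end` must use the second rule some number i of times and then the first, arriving at c τᵢ. The case of Add is immediate from its two rules. ∎

Picking does not remove a token from its pool. However, c receives one definite token, which it can store.

**Sweeps.** A sweep reads two old pools and builds two new ones with a fixed number of picks. For s, s′ ∈ {0,1}, we introduce nonterminals Done : Sweep, Slot_{ss′} : Sweep → Sweep and Put_{s′}, with the rules below.

```
Done       p0 p1 q0 q1 κ    →  κ q0 q1
Slot_ss' e p0 p1 q0 q1 κ    →  p_s (Put_s' e p0 p1 q0 q1 κ)
Put_0    e p0 p1 q0 q1 κ t  →  e p0 p1 (Add t q0) q1 κ
Put_1    e p0 p1 q0 q1 κ t  →  e p0 p1 q0 (Add t q1) κ
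```

Slot and Put have order 6. These rules are unsafe: the argument Add t q₀ has order 3 and contains the parameter t of order 1.

A *pattern* is a word u = ⟨s₁s′₁⟩ ⋯ ⟨sₙs′ₙ⟩ over the four letters ⟨ss′⟩. It determines the sweep

e_u := Slot_{sₙs′ₙ} (⋯ (Slot_{s₁s′₁} Done) ⋯).

For pairs of pools p = (p₀,p₁) and q = (q₀,q₁), we write p –u→ q if q can be obtained as follows. Start from (Nil, Nil). For j = n, …, 1, choose some iⱼ in the content of the old pool number sⱼ, and add the token with index iⱼ to the new pool number s′ⱼ.

**Lemma 2 (Sweeping).** For every pattern u, pair p and closed κ : Ret,

e_u p₀ p₁ Nil Nil κ ⇒ {κ q₀ q₁ : p –u→ q}.

*Proof.* By the rule for Slot, Lemma 1 and the rule for Put, each Slot_{ss′} picks any token of p_s and adds it to the new pool number s′. It then continues with the remaining sweep and with the same old pools. After n slots, Done passes the new pools to κ. ∎

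**Storing a Number.** Fix n ≥ 1. For 0 ≤ i, i′ ≤ n, let u(i,i′) be the pattern of length n in which

- sⱼ = 0 exactly when j ≤ i, and
- s′ⱼ = 0 exactly when j ≤ i′.

A pair p is *full* if ⟦p₀⟧ ∪ ⟦p₁⟧ contains {1,…,n}. It *encodes* i if ⟦p₀⟧ and ⟦p₁⟧ partition {1,…,n} and ⟦p₀⟧ has i elements.

The sweep for u(i,i′) means "the stored number is i; replace it with i′". It may run even when that claim is false, but then it loses a token.

**Lemma 3 (Conservation).** Let u = u(i,i′).

1. If p –u→ q and q is full, then p is full and q encodes i′.
2. If p –u→ q, q is full and p encodes j, then j = i.
3. If p encodes i, or p = (All, All), then p –u→ q for some q that encodes i′.

*Proof.* (1) The contents of q consist of the n picks. They cover {1,…,n}, so the picks are pairwise distinct and are exactly 1,…,n. All of them come from p, so p is full. Exactly i′ of them go to q₀, and the others go to q₁.

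(2) The picks are distinct, with i taken from p₀ and n−i from p₁. Hence i ≤ j and n−i ≤ n−j.

(3) Pick each of 1,…,n exactly once. The hypothesis ensures that i of them can be taken from p₀ and the rest from p₁. ∎

**An Example.** Let n = 3, and let the pools have contents {1} and {2,3}, so that they encode 1.

| Claim | Pattern | Picks for j = 1, 2, 3 | New contents |
|---|---|---|---|
| 1 becomes 2 (true) | ⟨00⟩⟨10⟩⟨11⟩ | 1, 2, 3 | {1,2} and {3} |
| 2 becomes 3 (false) | ⟨00⟩⟨00⟩⟨10⟩ | 1, 1, 2 or 1, 1, 3 | {1,2} or {1,3}, and ∅ |

After the false claim one token is missing, and no later sweep can restore it.

## 4 Simulating Two-Way Heads

We now prove our main result.

**Theorem 4 (Simulation).** Let k ≥ 1 and let K be a language in k-EXPTIME. There are a grammar G of order at most k+5 and a logspace map x ↦ w(x), with |w(x)| = O(|x|²+1), such that

x ∈ K if and only if w(x) ∈ L(G).

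The word w(x) first lists the legal head moves on x, and then lists all the tokens. The grammar builds one sweep for each move as it prints the first part. It then runs an automaton for K silently, and finally prints tokens from its pools.

**The Control Language.** By (F3), K is accepted by a two-way (k+1)-iterated pushdown automaton M with r heads. Its tape holds ⊢x⊣, with positions 0,…,n, where n = |x|+1. All heads start on the endmarker ⊢.

Let Γ be the finite set of pairs γ = (σ,δ), where σ is a tape symbol and δ ∈ {−1,0,1}. An *instruction* (h,γ) says that head h reads σ and moves by δ. A word of instructions is *consistent with x* if every head, starting at position 0 and following its own instructions, stays on the tape and reads the stated symbols.

Let M₀ be the following one-way (k+1)-iterated pushdown automaton over instructions. It first reads (h,(⊢,0)) for h = 1,…,r. It then simulates the control and the storage of M. For each transition of M that it chooses, it reads the r instructions stating what the heads see and how they move. It accepts when M does. Clearly,

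(∗)  x ∈ K if and only if M₀ accepts some word consistent with x.

By (F2), the language of M₀ is generated by a grammar G₀ of order k+1. Let S₀ be its start symbol.

**The Word w(x).** For every position i and every δ with 0 ≤ i+δ ≤ n, form the *block*

u(i, i+δ) (σᵢ, δ),

where σᵢ is the tape symbol at position i. A block is a pattern followed by a letter of Γ. Let table(x) be the concatenation of all blocks, in a fixed order. With a fresh letter #, set

w(x) := table(x) # (a¹b a²b ⋯ aⁿb #)ʳ.

There are at most 3(n+1) blocks, each of length n+1. Hence |w(x)| = O(n²), and w(x) is computable in logarithmic space.

**The Grammar.** The terminals of G are a, b, #, the four letters ⟨ss′⟩ and the letters of Γ. We use two lists of parameters:

- **f** contains one parameter f_γ : Sweep for each γ ∈ Γ;
- **p** contains two parameters pʰ₀, pʰ₁ : Pool for each head h.

Besides the rules of Sect. 3, G has three groups of rules. The first group prints a table and stores it in **f**. Here Fail : Sweep has no rules.

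```
S                     →  Read Done Fail … Fail
Read e f              →  ⟨ss'⟩ (Read (Slot_ss' e) f)
Read e f              →  γ (Read Done f[f_γ := Or e f_γ])
Read e f              →  # (S0† f All … All)
Or e e' p0 p1 q0 q1 κ →  e p0 p1 q0 q1 κ  |  e' p0 p1 q0 q1 κ
```

The second group runs G₀. Let Mem be the type Pool → ⋯ → Pool → o with 2r arguments, which has order 4. For a term t of G₀, define t† by making the following replacements:

- the type o becomes Mem;
- each nonterminal X becomes X† **f**;
- each terminal (h,γ) becomes Op_{h,γ} **f**;
- `end` becomes Out₁.

The rules are:

```
X† f x1 … xm p    →  t† p          for each rule X x1 … xm → t of G0
Op_h,γ f y p      →  f_γ p^h_0 p^h_1 Nil Nil (Back_h y p)
Back_h y p q0 q1  →  y p[p^h_0 := q0, p^h_1 := q1]
```

Here y has type Mem. The third group prints tokens, with h ranging over 1,…,r.

```
Out_h p      →  p^h_0 (Print_h p)  |  p^h_1 (Print_h p)  |  # (Out_(h+1) p)
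Print_h p t  →  t (Out_h p)
Out_(r+1) p  →  end
```

Replacing o with Mem raises the order of a type by 4. So X† has order at most max(6, k+5) = k+5. Every other nonterminal has order at most 6.

**Correctness.** Fix x. A run from S prints table(x)# in exactly one way. It arrives at S₀† **f** All … All, where f_γ is now a closed term: an Or-list of the sweeps e_u for which uγ is a block of table(x). From here on, t† refers to these closed terms.

A *memory* is a list of r pairs of pools. We write **p** –(h,γ)→ **q** if the h-th pairs satisfy pʰ –u→ qʰ for some block uγ, and all other pairs are unchanged. This notation extends to words of instructions by composition.

**Lemma 5 (Control).** Let t be a closed term of G₀ of type o, and let **p** be a memory. Then t† **p** generates a word v if and only if there are z and **q** such that t generates z in G₀, **p** –z→ **q**, and Out₁ **q** generates v.

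*Proof.* Consider the three shapes of t.

- Let t = X t₁ … tₘ. The translation commutes with substitution, so the steps of t† **p** are exactly the steps to t′† **p**, where t → t′ in G₀.
- Let t = (h,γ) t′. The rules for Op and Or, Lemma 2 and the rule for Back give t† **p** ⇒ {t′† **q** : **p** –(h,γ)→ **q**}.
- Let t = `end`. Then t† **p** is Out₁ **p**.

The "only if" direction follows by induction on the length of the run in G. The "if" direction follows by induction on the length of the run in G₀. ∎

**Lemma 6 (Output).** The term Out₁ **q** generates (a¹b ⋯ aⁿb #)ʳ if and only if all pairs of **q** are full.

*Proof.* By Lemma 1, this term generates exactly the words v₁# ⋯ vᵣ# in which each vₕ is a concatenation of words aⁱb with i ∈ ⟦qʰ₀⟧ ∪ ⟦qʰ₁⟧. Such a factorization of vₕ is unique. ∎

*Proof of Theorem 4.* By Lemmas 5 and 6, w(x) ∈ L(G) if and only if some z ∈ L(G₀) takes the memory (All, …, All) to a memory whose pairs are all full. By (∗), it suffices to show that a word z ∈ L(G₀) can do so exactly when it is consistent with x.

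Suppose that z is consistent with x. For each instruction, use the block of the actual position of its head. By Lemma 3(3), the choices can be made so that, after each instruction, the pair of that head encodes its new position. Every head has at least one instruction, so all final pairs are full.

Conversely, suppose that all final pairs are full, and fix a head h. Applying Lemma 3(1) backwards along z shows that all its pairs are full.

Its first instruction is (h,(⊢,0)), whose only block has pattern u(0,0). By Lemma 3(1), the resulting pair encodes 0.

Now assume that its pair encodes its current position j, and that its next instruction is (h,(σ,δ)). The block used for this instruction has pattern u(i,i+δ), where σᵢ = σ and 0 ≤ i+δ ≤ n. Lemma 3(2) gives i = j, so the head really reads σ and stays on the tape. By Lemma 3(1), the new pair encodes j+δ. By induction, z is consistent with x. ∎

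## 5 The Complexity of Higher-Order Languages

The reduction is quadratic for every K, whatever the number of heads. This gives an unconditional lower bound already for k = 1.

**Theorem 7 (Failure of Context-Sensitivity).** For every c ≥ 1 there is a word language of order 6 that is not in NSPACE(nᶜ). In particular, some word language of order 6 is not context-sensitive.

*Proof.* By the time hierarchy theorem, there is a language K in 1-EXPTIME that cannot be decided in time 2^{O(n^{2c})}. Let G be given by Theorem 4. If L(G) were in NSPACE(nᶜ), it could be decided in time 2^{O(nᶜ)}. Since |w(x)| = O(|x|²+1), we could then decide K in time 2^{O(n^{2c})}, a contradiction. ∎

**Corollary 8 (Jumps Cannot Be Eliminated).** Some word language of order 6 is generated by no safe grammar, of any order. Equivalently, some nondeterministic collapsible pushdown automaton of order 6 is equivalent to no nondeterministic iterated pushdown automaton.

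*Proof.* Combine Theorem 7 with (F1). The second formulation follows from (F2) and from the equivalence between grammars and collapsible pushdown automata of the same order [15]. ∎

The IAM does evaluate unsafe terms without jumping, but its logs are trees of unbounded depth. By Corollary 8, no machine whose storage is an iterated stack can do the same for all grammars, even nondeterministically.

**Corollary 9 (Elementary Completeness).** For m ≥ 6, every language of order m is in (m−1)-EXPTIME, and some language of order m is (m−5)-EXPTIME-hard. Hence the languages that are logspace-reducible to a higher-order language are exactly the elementary ones.

*Proof.* The upper bound is (F4). For the lower bound, apply Theorem 4 to a complete language. ∎

For safe grammars the corresponding class is NP, by (F1) and the existence of an NP-complete indexed language [24].

**The Space of Evaluators.** An *evaluator* for G is a nondeterministic Turing machine, with a write-only output tape, whose successful runs print exactly the words of L(G). It *works in output space s* if every w ∈ L(G) is printed by some run using space at most s(|w|).

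This definition covers the Krivine machine and the PaJAM at any depth, once they are extended with choice. It allows any representation of their data structures, any garbage collector, and any preliminary transformation of G. By (F1), every safe grammar has an evaluator with linear output space: it guesses w, checks it and prints it.

**Corollary 10 (Space Lower Bound).** Some grammar of order 6 has no evaluator with linear output space. For every k ≥ 0, some grammar of order k+7 has no evaluator with output space exp_k(n^{O(1)}).

*Proof.* An evaluator with output space s puts L(G) in NSPACE(s), for the bounds s considered here. Indeed, one runs it within that space and compares its output with the given word.

The first claim now follows from Theorem 7. For the second, nondeterministic space exp_k(n^{O(1)}) is contained in (k+1)-EXPTIME. Apply Theorem 4 to a language that is in (k+2)-EXPTIME but not in (k+1)-EXPTIME. ∎

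## 6 Equivalence of Recursion Schemes

The output of a program can also reveal arithmetic facts when two programs are compared. A *recursion scheme* is a grammar with exactly one rule for each nonterminal, and with terminals of any arity. Unfolding its start symbol yields a possibly infinite tree. Two schemes are *equivalent* if they yield the same tree.

**Theorem 11 (Undecidability of Equivalence).** Equivalence of recursion schemes of order 4 is undecidable, even for safe schemes.

*Proof.* Let P and Q be polynomials in x₁,…,xₘ with coefficients in ℕ. It is undecidable whether P(x) = Q(x) has a solution in ℕᵐ [21]. We build two schemes that are equivalent exactly when it has none.

*Arithmetic.* Let N := (o → o) → o → o be the type of Church numerals. We use the usual rules:

```
Zero s z       →  z
Succ u s z     →  s (u s z)
Plus u v s z   →  u s (v s z)
Times u v s z  →  u (v s) z
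```

We write + and × for Plus and Times. The next rules define terms of type D := N → N → N, which has order 3. In them f, g and d have type D, and we omit the two final arguments s z on both sides.

```
Fst u v        →  u
Snd u v        →  v
Inc u v        →  Succ v
Twice d u v    →  d u (d u v)
Pos f g d u v  →  f u v × f u (d u v)  +  g u v × g u (d u v)
Neg f g d u v  →  f u v × g u (d u v)  +  g u v × f u (d u v)
```

None of these rules is recursive, so they define simply typed λ-terms acting on numerals. Set (f₀,g₀,d₀) := (Fst, Snd, Inc), and

(fⱼ₊₁, gⱼ₊₁, dⱼ₊₁) := (Pos fⱼ gⱼ dⱼ, Neg fⱼ gⱼ dⱼ, Twice dⱼ).

Then dⱼ(u,v) = v + 2ʲ. The integer-valued difference Δⱼ := fⱼ − gⱼ satisfies

Δ₀(u,v) = u − v  and  Δⱼ₊₁(u,v) = Δⱼ(u,v) · Δⱼ(u, v+2ʲ).

By induction, Δⱼ(u,v) is the product of the numbers u−v−i for 0 ≤ i < 2ʲ. Therefore

(∗∗)  fⱼ(u,v) = gⱼ(u,v) if and only if 0 ≤ u − v < 2ʲ.

*The two schemes.* Let U and V be terms of type N, with parameters x₁,…,xₘ, that compute P² + Q² and 2PQ + 1. Thus U − V = (P−Q)² − 1.

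Write |x| for x₁+⋯+xₘ. Compute an integer c ≥ 1 such that (P(x)+Q(x))² ≤ 2^{c(1+|x|)} for all x. If P+Q has degree ℓ and its coefficients sum to C, any c with c ≥ 2ℓ and 2ᶜ ≥ C² will do.

Let br be a terminal of arity m+1. The first scheme has the rules above together with:

```
S               →  Loop_c Fst Snd Inc Zero … Zero
Loop_i f g d x  →  Loop_(i−1) (Pos f g d) (Neg f g d) (Twice d) x     (1 ≤ i ≤ c)
Loop_0 f g d x  →  br (f U V a end) R_1 … R_m
```

Here Rᵢ is Loop_c f g d x with xᵢ replaced by Succ xᵢ. The second scheme differs only in having g U V a end in place of f U V a end.

Both schemes have order 4. They are safe: the parameters inside every argument of order 3, 2 or 1 have at least that order.

*Comparison.* The two trees have the same br-nodes. Consider one that is reached by taking the branch Rᵢ exactly xᵢ times, for each i; every x ∈ ℕᵐ arises in this way. Put j := c(1+|x|). The first child of this node is a chain of letters a, followed by `end`. The chain has length fⱼ(U,V) in the first tree and gⱼ(U,V) in the second.

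By (∗∗), these lengths agree exactly when 1 ≤ (P(x)−Q(x))² ≤ 2ʲ. The upper bound always holds, by the choice of c. So the trees are equal if and only if P(x) ≠ Q(x) for every x. ∎

Every scheme is a simply typed term with recursion, and its tree is the Böhm tree of that term. Hence equality of Böhm trees in the λY-calculus is undecidable too.

## 7 Conclusion

Storing a low-order value inside a higher-order closure lets a nondeterministic program keep counters whose correctness is certified by its output. This raises the complexity of its language from NP to any elementary level. Consequently, the pointers of game machines cannot be traded for deeper stacks, and no choice of backtracking depth gives a space bound polynomial in the output.

The exact thresholds remain open. Context-sensitivity is undetermined at orders 4 and 5, elimination of unsafety at orders 3 to 5, and decidability of equivalence at orders 2 and 3. Four exponentials also separate the two bounds of Corollary 9.
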